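\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\one}{\mathbf 1}

\title{Polynomial Integrality Gaps for Directed Multicut:\\ All Small Linear Programs and Sum-of-Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Directed Multicut problem, we must delete a cheapest set of arcs that disconnects given source--sink pairs. Chuzhoy and Khanna [JACM'09] proved that its flow relaxation has a polynomial integrality gap. A stronger relaxation might avoid this barrier. That is what happens for Directed Steiner Tree, where linear programs of polynomial size bring a polynomial gap down to $n^{\varepsilon}$, for every fixed $\varepsilon>0$.

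We show that no small linear program does the same for Directed Multicut. There is a constant $\delta>0$ such that, on some acyclic graphs with $n$ vertices, every linear relaxation with at most $2^{n^\delta}$ inequalities has integrality gap at least $n^\delta$. The relaxation may depend on the graph and use arbitrary auxiliary variables. We also show that level $r$ of the Sum-of-Squares hierarchy has gap $\widetilde\Omega((n/r)^{1/18})$, so the gap stays polynomial for $n^{1-\varepsilon}$ levels. For level $r$ of the Sherali-Adams hierarchy we obtain $\widetilde\Omega(n^{1/7}/r^2)$. The last two bounds extend to Directed Sparsest Cut. All the results are unconditional.
\end{abstract}

\section{Introduction}

An instance of Directed Multicut consists of a directed graph on $n$ vertices, non-negative arc costs, and a set $\mathcal D$ of ordered pairs of vertices. The task is to delete arcs of minimum total cost so that no pair $(s,t)\in\mathcal D$ is joined by a path from $s$ to $t$. In Directed Sparsest Cut, one minimizes the cost of the deleted arcs divided by the number of pairs they separate. These are the cut problems associated with maximum multicommodity flow and maximum concurrent flow.

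In undirected graphs, the flow relaxation of multicut has a logarithmic gap \cite{GVY}, and for sparsest cut a semidefinite relaxation does better than the flow relaxation \cite{ALN}. In directed graphs only polynomial approximation ratios are known. After the ratios $O(\sqrt{n\log n})$ of Cheriyan, Karloff, and Rabani \cite{CKR} and $O(\sqrt n)$ of Gupta \cite{Gupta}, Agarwal, Alon, and Charikar \cite{AAC} obtained $\widetilde O(n^{11/23})$. Bodwin and Ba \cite{BB} recently bounded the flow-cut gap by $n^{1/3+o(1)}$. All of these bounds are relative to the flow relaxation.

Chuzhoy and Khanna \cite{CK} showed that this relaxation has gap $\widetilde\Omega(n^{1/7})$. They also proved hardness of approximation within $2^{\log^{1-\varepsilon}n}$ unless $\mathrm{NP}\subseteq\mathrm{ZPP}$, and within a polynomial factor under an additional hypothesis on PCPs.

A polynomial gap for flows need not carry over to other relaxations. The flow relaxation of Directed Steiner Tree also has a polynomial gap \cite{LL}. Yet after a preprocessing step, $O(1/\varepsilon)$ levels of a lift-and-project hierarchy reduce the gap to $n^\varepsilon$, and logarithmically many levels make it polylogarithmic \cite{Rothvoss,FKK}. This raises two questions.
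\begin{center}
\textit{For every fixed $\varepsilon>0$, does Directed Multicut have a linear relaxation of\\ polynomial, or even quasi-polynomial, size with integrality gap $n^\varepsilon$?}
\end{center}
\begin{center}
\textit{How many levels of Sum-of-Squares are needed to get below a polynomial gap?}
\end{center}

\subsection{Our results}

The relaxations below are defined in Section \ref{sec:prelim}. All our instances are acyclic.

\subsubsection{Arbitrary linear programs}

We answer the first question negatively.

\begin{theorem}[Main result]\label{thm:lp}
There is a constant $\delta>0$ such that for every large enough $n$, there is a graph on $n$ vertices with a set of pairs for which every linear relaxation of Directed Multicut with at most $2^{n^\delta}$ inequalities has integrality gap at least $n^\delta$.
\end{theorem}

The constraints may depend arbitrarily on the graph and the pairs, and need not be efficiently computable. As usual for extended formulations, the costs appear only in the objective.

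\subsubsection{Hierarchies}

We apply the hierarchies to the \emph{distance LP}, which has a variable for every ordered pair of vertices and all triangle inequalities. The path constraints of the usual relaxation are sums of these constraints, so the bounds also hold for its lifts.

\begin{theorem}\label{thm:sos}
For all $n$ and $r\ge1$ with $n/r$ large enough, there is an instance of Directed Multicut on $n$ vertices for which level $r$ of the Sum-of-Squares hierarchy has integrality gap
\[
\Omega\left(\frac{(n/r)^{1/18}}{\log(n/r)}\right).
\]
\end{theorem}

Thus a subpolynomial gap requires $n^{1-o(1)}$ levels, and a constant gap requires $\Omega(n)$ levels. For Sherali-Adams we keep the exponent $1/7$ of \cite{CK}.

\begin{theorem}\label{thm:sa}
For every large enough $n$, there is an instance of Directed Multicut on $n$ vertices for which, for every $r\ge1$, level $r$ of the Sherali-Adams hierarchy has integrality gap $\Omega(n^{1/7}/(r^2\log^2n))$.
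\end{theorem}

\begin{corollary}\label{cor:sparsest}
Theorems \ref{thm:sos} and \ref{thm:sa} hold for Directed Sparsest Cut, with the bounds divided by $O(\log n)$.
\end{corollary}

\subsection{Our techniques}

\paragraph{The construction.} A \emph{ladder} is a sequence of disjoint sets called rungs, and we break it by deleting a whole rung. We start from ladders on a common ground set such that breaking many of them requires deleting a constant fraction of the elements. We take the product of this system with a family of lines in which a path that leaves a line never comes back to it. The product is a version of the labeling construction of Chuzhoy and Khanna \cite{CK}; see also its treatment through path systems by Bodwin, Hoppenworth, and Trabelsi \cite{BHT}. We let disjoint ladders use lines of the same direction. The number of labels is then independent of the number of ladders, which is why Theorem \ref{thm:sos} reaches almost linearly many levels.

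\paragraph{Distances that depend on one ladder.} Reachability after a deletion depends on many choices, so it is hard to control with low-degree polynomials. We replace it by a transitive relation in which each pair of vertices depends on a single choice.

\paragraph{Hiding the contradiction.} The rungs of a ladder encode the affine functions over $\F_q$. A rung proposes values for a few variables. If all ladders could agree on these values, deleting a $1/q$ fraction of the elements would break them all. They cannot agree, but Sum-of-Squares does not detect this. Here we use the argument of Grigoriev \cite{Grigoriev} and Schoenebeck \cite{Schoenebeck}, with codes over larger fields as in \cite{Tulsiani,BCGVZ}.

\paragraph{From one hierarchy to all linear programs.} We follow the lifting method of Kothari, Meka, and Raghavendra \cite{KMR}, which builds on \cite{CLRS,GLMWZ}. Lifting our variables bit by bit would make the graph quasi-polynomial in the gap. We instead lift a whole field element at once, and we attach only one index to each ladder and to each element. The graph then has polynomial size. We include a full proof, in which the required decomposition of rectangles follows from a short potential argument.

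\subsection{Further related works}

The closest work is \cite{CK}, whose hardness proof reduces constraint satisfaction to Directed Multicut. Our Sum-of-Squares instance can be seen as a reduction of that kind, tailored to one random constraint system. We are not aware of an earlier polynomial lower bound for this problem against growing levels of a hierarchy, or against general linear programs. Polynomial Sum-of-Squares gaps are known for Densest $k$-Subgraph \cite{BCGVZ} and for graph spanners \cite{DNZ}. Lower bounds against general linear programs are known for constraint satisfaction \cite{CLRS,KMR} and vertex cover \cite{BFPS}, among other problems. For Directed Steiner Tree, Azar, Panigrahi, and Vardi \cite{APV} recently ruled out a polylogarithmic approximation in polynomial time under Almost-ETH.

\subsection{Overview of the paper}

Section \ref{sec:prelim} defines the relaxations, and Section \ref{sec:construction} builds the instances. We prove Theorem \ref{thm:sos} in Section \ref{sec:sos}, and use its solution to prove Theorem \ref{thm:lp} in Section \ref{sec:lp}. Sections \ref{sec:sa} and \ref{sec:sparsest} prove Theorem \ref{thm:sa} and Corollary \ref{cor:sparsest}.

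\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, and logarithms are in base $2$. A \emph{multicut} is a set of arcs whose deletion separates every pair of $\mathcal D$. The minimum cost of a multicut under costs $c$ is $\OPT(c)$, or simply $\OPT$.

\paragraph{The distance LP.} There is a variable $y_{uv}$ for every ordered pair of vertices. We minimize $\sum_e c_ey_e$ over the arcs $e$, subject to
\begin{align*}
y_{uw}&\le y_{uv}+y_{vw} &&\text{for all }u,v,w,\\
y_{st}&=1&&\text{for all }(s,t)\in\mathcal D,\\
y_{uu}=0,\quad 0&\le y_{uv}\le1&&\text{for all }u,v.
\end{align*}
In a $0/1$ solution, the arcs with $y_e=1$ form a multicut. Conversely, a multicut gives a $0/1$ solution of no larger cost, by setting $y_{uv}=0$ exactly when $v$ is still reachable from $u$. We write each constraint as $g\ge0$ for an affine function $g$, using two inequalities for an equation.

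\paragraph{Hierarchies.} Polynomials are taken modulo $y_{uv}^2=y_{uv}$. A solution to level $r$ of \emph{Sum-of-Squares} is a linear functional $\pE$ on polynomials of degree at most $2r+1$ with $\pE[1]=1$, $\pE[f^2]\ge0$ and $\pE[f^2g]\ge0$, for every $f$ of degree at most $r$ and every constraint $g\ge0$. A solution to level $r$ of \emph{Sherali-Adams} is a linear functional on polynomials of degree at most $r+1$ with $\pE[1]=1$ and $\pE[fg]\ge0$, for every constraint and every product $f$ of at most $r$ factors $y_{uv}$ or $1-y_{uv}$. In both cases the value is $\pE[\sum_ec_ey_e]$, and the integrality gap is $\OPT$ divided by the minimum value.

Each product $fg$ in the second definition involves at most $2r+3$ vertices. To obtain a Sherali-Adams solution it therefore suffices to give, for every set $U$ of at most $2r+3$ vertices, a distribution $\mu_U$ on $\{0,1\}^{U\times U}$ that satisfies the constraints inside $U$ with probability one, such that $\mu_U$ is the marginal of $\mu_{U'}$ whenever $U\subseteq U'$.

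\paragraph{Linear relaxations.} Fix a graph and its pairs. A \emph{linear relaxation} is a polyhedron in variables $(x,x')$, with $x$ indexed by the arcs, whose projection on $x$ contains the incidence vector of every multicut. We count only its inequalities; equations are free. Its integrality gap is at most $\gamma$ if, for every cost vector $c\ge0$, the inequality $c\cdot x\ge\OPT(c)/\gamma$ holds on the polyhedron.

\section{The construction}\label{sec:construction}

\subsection{Ladder systems}

A \emph{ladder system} of length $L$ with $D$ colors has a ground set $W$ and a non-empty set $I$ of ladders. Each ladder $i$ has a color in $[D]$ and pairwise disjoint non-empty \emph{rungs} $X_{i,1},\dots,X_{i,L}\subseteq W$. Different ladders of the same color have no element in common. Some colors may be unused.

A set $S\subseteq W$ \emph{breaks} a ladder if it contains one of its rungs. The system is \emph{sound} if every set of at most $|W|/32$ elements breaks at most $|I|/4$ ladders.

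\subsection{The graph}

\paragraph{Points and lines.} The set of \emph{points} is $P=[2L]\times\mathbb Z_{2LD}\times\mathbb Z_{2LD^2}$. A \emph{line of color} $c\in[D]$ is a set of the form
\[
\{(\tau,\ \beta_1+\tau c,\ \beta_2+\tau c^2):\tau\in[2L]\}.
\]
The lines of each color partition $P$. We write $p\to_c p'$ if $p$ and $p'$ lie on a common line of color $c$ and $p$ has the smaller first coordinate.

\begin{lemma}\label{lem:lines}
If $p_0\to_{c_1}p_1\to_{c_2}\dots\to_{c_\ell}p_\ell$ and $p_0\to_cp_\ell$, then $c_1=\dots=c_\ell=c$.
\end{lemma}
\begin{proof}
Let $\tau_j>0$ be the increase of the first coordinate in step $j$, and let $\tau=\sum_j\tau_j<2L$. The integers $\sum_j\tau_jc_j$ and $\tau c$ are congruent modulo $2LD$ and lie in $[0,2LD)$, so they are equal. Likewise $\sum_j\tau_jc_j^2=\tau c^2$. Hence $\sum_j\tau_j(c_j-c)^2=0$.
\end{proof}

\paragraph{Vertices and arcs.} Let $Q=|P||W|=8L^3D^3|W|$. For every $(p,w)\in P\times W$ there are two vertices $(p,w)^-$ and $(p,w)^+$, and a \emph{unit arc} of cost $1$ from the first to the second.

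For every ladder $i$, say of color $c$, and every line $\Lambda$ of color $c$, we form a \emph{tube} $T$ of color $c$. It contains two new terminals $s_T,t_T$ and all vertices $(p,w)^\pm$ with $p\in\Lambda$ and $w$ in a rung of $i$. The pair $(s_T,t_T)$ is added to $\mathcal D$. The tube has the following \emph{connectors}, each of cost $Q$, where $p,p'\in\Lambda$:
\begin{align*}
s_T&\to(p,w)^-&&\text{for }w\in X_{i,1},\\
(p,w)^+&\to(p',w')^-&&\text{for }p\to_cp',\ w\in X_{i,j},\ w'\in X_{i,j+1},\ j<L,\\
(p,w)^+&\to t_T&&\text{for }w\in X_{i,L}.
\end{align*}
The graph is acyclic and has $2Q+|I||P|/L$ vertices. For $p\in\Lambda$ and $w\in X_{i,j}$, we say that the unit arc $(p,w)$ is \emph{on rung $j$} of $T$. Its tail has \emph{height} $h_T=2j-1$ and its head has height $h_T=2j$. We also put $h_T(s_T)=0$ and $h_T(t_T)=2L+1$.

Tubes of the same color are vertex-disjoint. Each connector belongs to exactly one tube: this is clear if it has a terminal, and otherwise its two points determine its color by Lemma \ref{lem:lines}.

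\begin{lemma}\label{lem:convex}
A directed path between two vertices of a tube $T$ uses only vertices of $T$, and all its connectors belong to $T$.
\end{lemma}
\begin{proof}
Terminals cannot be interior vertices of a path, and all arcs at $s_T$ and $t_T$ belong to $T$. We may therefore assume that the path has no terminal. Its first and last points lie on the line of $T$, so by Lemma \ref{lem:lines} all its connectors have the color of $T$. A connector of that color leaving a vertex of $T$ belongs to $T$. A unit arc leaving a vertex of $T$ also stays in $T$. The claim follows by induction along the path.
\end{proof}

\subsection{Ruling out integral solutions}

\begin{lemma}\label{lem:opt}
If the ladder system is sound, then $\OPT\ge Q/128$.
\end{lemma}
\begin{proof}
Let $F$ be a set of arcs of cost less than $Q/128$. It contains no connector. Let $S_p$ be the set of $w$ such that the unit arc $(p,w)$ is in $F$. Fewer than a quarter of the points have $|S_p|>|W|/32$.

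Choose uniformly a ladder $i$, then a line of its color, then a point $p$ on this line. The point is uniform in $P$ and independent of $i$. Hence $S_p$ breaks $i$ with probability less than $1/4+1/4$. It follows that some tube, of a ladder $i$, has $L$ points $p_1,\dots,p_L$ whose sets do not break $i$. Order them by first coordinate, and pick $w_j\in X_{i,j}\setminus S_{p_j}$. The unit arcs $(p_1,w_1),\dots,(p_L,w_L)$ lie on a path between the terminals of this tube that avoids $F$.
\end{proof}

\subsection{Distances from local choices}

We say that $(u,v)$ is \emph{linked by} a tube $T$ if $u,v\in T$ and some path from $u$ to $v$ contains a connector. By Lemma \ref{lem:convex}, a pair is linked by at most one tube. The two ends of a unit arc are not linked.

Given any set $F$ of unit arcs and any rung $j_T\in[L]$ for each tube, define
\begin{equation}\label{eq:y}
y_{uv}=\begin{cases}
1&\text{if $v$ is not reachable from $u$ in the whole graph,}\\
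\one[(u,v)\in F]&\text{if $(u,v)$ is a unit arc,}\\
\one[h_T(u)<2j_T\le h_T(v)]&\text{if $(u,v)$ is linked by $T$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
The definition and the next lemma remain valid if we add isolated vertices, which we do to reach a prescribed $n$.

\begin{lemma}\label{lem:triangle}
We have $y_{uu}=0$ for all $u$, $y_{st}=1$ for all $(s,t)\in\mathcal D$, and $y_e=0$ for every connector $e$. If $y_{uw}>y_{uv}+y_{vw}$, then $(u,w)$ is linked by a tube $T$, and one of $(u,v)$, $(v,w)$ is a unit arc on rung $j_T$ of $T$ that is not in $F$.
\end{lemma}
\begin{proof}
The pair $(s_T,t_T)$ is linked by $T$, and a connector goes from an even height to the next odd height. This gives the first sentence.

Suppose that $y_{uw}=1$ and $y_{uv}=y_{vw}=0$. Then $v\notin\{u,w\}$, and there is a path from $u$ through $v$ to $w$. Unit arcs are never consecutive, so this path contains a connector. Thus $y_{uw}=1$ comes from the third case of \eqref{eq:y}, for some tube $T$. By Lemma \ref{lem:convex}, $v\in T$. One of the pairs $(u,v)$, $(v,w)$, call it $(a,b)$, satisfies $h_T(a)<2j_T\le h_T(b)$. Since $y_{ab}=0$, it is not linked by $T$. It is therefore a unit arc, its heights put it on rung $j_T$, and it is not in $F$.
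\end{proof}

\subsection{Random ladders}\label{sec:random}

Let $\Gamma$ be an abelian group of order $L\ge256$. We fix a numbering of its elements, and use them to index the rungs. Let $N\ge1$ and
\[
K=\lceil8\log L\rceil,\qquad D=128L,\qquad W=[K]\times[N]\times\Gamma,\qquad I=[D]\times[N].
\]
The set $\{k\}\times\{\nu\}\times\Gamma$ is the \emph{block} $(k,\nu)$. Take bijections $g_k:\Gamma\to\Gamma$, permutations $\pi_{c,k}$ of $[N]$, and \emph{shifts} $\sigma_{i,k}\in\Gamma$. The ladder $i=(c,\nu)$ has color $c$ and rungs
\[
X_{i,\zeta}=\{(k,\ \pi_{c,k}(\nu),\ g_k(\zeta)+\sigma_{i,k}):k\in[K]\}\qquad(\zeta\in\Gamma).
\]
Each ladder meets $K$ blocks, and each block is met by exactly one ladder of each color. So this is a ladder system. Its graph has $\Theta(Q)=\Theta(L^7KN)$ vertices.

\begin{lemma}\label{lem:sound}
Fix the bijections and the permutations. If the shifts are independent and uniform, the system is sound with probability at least $3/4$.
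\end{lemma}
\begin{proof}
Fix $S$ with $|S|\le|W|/32$. A block is \emph{heavy} if $S$ contains more than half of it. At most a $1/16$ fraction of the blocks are heavy, so at most $|I|/8$ ladders meet $K/2$ or more heavy blocks. For any other ladder, a fixed rung lies in $S$ with probability at most $2^{-K/2}$. These ladders are thus broken independently, each with probability at most $L2^{-K/2}\le2^{-K/4}$. The probability that $|I|/8$ of them are broken is at most $2^{|I|-K|I|/32}\le2^{-K|I|/64}$, as $K\ge64$. There are at most $2^{|W|}=2^{K|I|/128}$ sets $S$, and a union bound concludes the proof.
\end{proof}

\section{A lower bound for Sum-of-Squares}\label{sec:sos}

\subsection{The instance}

Let $q$ be a large enough prime and let $d=2r+6$. We use the system of Section \ref{sec:random} with
\[
\Gamma=\F_q^2,\qquad L=q^2,\qquad g_k(\zeta_0,\zeta_1)=(\zeta_0+k\zeta_1,\ \zeta_1).
\]
Note that $K<q$. We set
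\[
C=4eD(6K)^{3/2},\qquad\eta=\frac1{2C^2},\qquad N=\lceil2Kd/\eta\rceil=\Theta(rq^4\log^4q).
\]
For a set $A$ of ladders, let $\mathrm{rep}(A)$ be $K|A|$ minus the number of blocks met by $A$.

\begin{lemma}\label{lem:expansion}
The permutations can be chosen so that $\mathrm{rep}(A)<(\frac32-\frac1K)|A|$ whenever $1\le|A|\le2Kd$.
\end{lemma}
\begin{proof}
Choose them independently and uniformly, and let $\beta=\frac32-\frac1K$. Fix $A$ of size $s\le\eta N$ and reveal its $Ks$ blocks one by one. Given the past, each repeats an earlier block with probability at most $s/(N-s)\le2s/N$. With $\ell=\lceil\beta s\rceil\ge s$, we get
\[
\Pr[\mathrm{rep}(A)\ge\beta s]\le\binom{Ks}{\ell}\Big(\frac{2s}N\Big)^{\ell}\le\Big(\frac{6Ks}N\Big)^{\beta s}.
\]
There are at most $(eDN/s)^s$ sets of size $s$. So some set of this size fails with probability at most $(\frac14C\eta^{1/2-1/K})^s$. For large $q$ we have $C\le q^3$, and $K\ge16\log q$ gives $C^{4/(K-2)}\le2$. Hence $\eta\le C^{-2K/(K-2)}$, that is, $C\eta^{1/2-1/K}\le1$. The total failure probability is at most $\sum_{s\ge1}4^{-s}<1$.
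\end{proof}

We fix such permutations, and then fix shifts for which the system is sound.

Let $z=(z_i)_{i\in I}\in\Gamma^I$ select one rung of each ladder. Let $\xi_{i,k}(z_i)\in\F_q$ be the first coordinate of $g_k(z_i)+\sigma_{i,k}$. We call it the value that $i$ \emph{proposes} for its $k$-th block. Two ladders \emph{agree} on a common block if they propose the same value for it. The \emph{owner} of a block, and of its elements, is the ladder of color $1$ that meets it.

Let $F(z)$ contain the unit arc $(p,(k,\nu,\gamma))$ exactly when the first coordinate of $\gamma$ is the value proposed for $(k,\nu)$ by its owner. For every $z$,
\begin{equation}\label{eq:cost}
|F(z)|=Q/q.
\end{equation}

\subsection{A functional under which all ladders agree}

For a vector $\alpha$ with entries or rows indexed by $I$, let $|\alpha|$ be the number of ladders at which it is non-zero. A \emph{relation} is a matrix $\lambda\in\F_q^{I\times[K]}$ such that, for every block $(k,\nu)$, the entries $\lambda_{i,k}$ of the ladders meeting this block sum to zero. Its \emph{boundary} $\partial\lambda\in\Gamma^I$ is given by $(\partial\lambda)_i=\sum_k\lambda_{i,k}\,(1,k)$. We have
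\begin{equation}\label{eq:relation}
\sum_{i,k}\lambda_{i,k}\,\xi_{i,k}(z_i)=\langle\partial\lambda,z\rangle-\phi(\lambda),\qquad\text{where }\phi(\lambda)=-\sum_{i,k}\lambda_{i,k}\,\xi_{i,k}(0).
\end{equation}

\begin{lemma}\label{lem:boundary}
If $\lambda$ is a relation and $|\lambda|\le2Kd$, then $|\lambda|\le K|\partial\lambda|$.
\end{lemma}
\begin{proof}
Assume $\lambda\ne0$, and let $A$ be its set of non-zero rows. Any two of the vectors $(1,k)$ are linearly independent. So a non-zero row with $(\partial\lambda)_i=0$ has at least three non-zero entries, and $\lambda$ has at least $3|\lambda|-2|\partial\lambda|$ non-zero entries in total. A block carrying $\ell>0$ of these entries has $\ell\ge2$, and contributes at least $\ell-1\ge\ell/2$ to $\mathrm{rep}(A)$. Thus $\mathrm{rep}(A)\ge\frac32|\lambda|-|\partial\lambda|$, and we apply Lemma \ref{lem:expansion}.
\end{proof}

Call $\alpha\in\Gamma^I$ \emph{derivable} if $|\alpha|\le d$ and $\alpha=\partial\lambda$ for a relation with $|\lambda|\le Kd$. Applying Lemma \ref{lem:boundary} to a difference of two such relations shows that $\lambda$ is unique, so we may write $\phi(\alpha)$ for $\phi(\lambda)$. The same lemma gives the following closure property.
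\begin{itemize}
\item[$(*)$] If $\alpha,\alpha'$ are derivable and $|\alpha\pm\alpha'|\le d$, then $\alpha\pm\alpha'$ is derivable and $\phi(\alpha\pm\alpha')=\phi(\alpha)\pm\phi(\alpha')$.
\end{itemize}

Let $\omega=e^{2\pi\sqrt{-1}/q}$ and $\chi_\alpha(z)=\omega^{\langle\alpha,z\rangle}$. A function on $\Gamma^I$ has \emph{degree} at most $\ell$ if it is a linear combination of the $\chi_\alpha$ with $|\alpha|\le\ell$. Every function of $\ell$ coordinates has degree at most $\ell$. On functions of degree at most $d$ we define a linear functional by
\[
\pE[\chi_\alpha]=\begin{cases}\omega^{\phi(\alpha)}&\text{if $\alpha$ is derivable,}\\0&\text{otherwise.}\end{cases}
\]
It satisfies $\pE[1]=1$, and it is real on real functions because $\phi(-\alpha)=-\phi(\alpha)$.

\begin{lemma}\label{lem:functional}
\begin{enumerate}
\item[(i)] If $f$ has degree at most $d/2$, then $\pE[|f|^2]\ge0$.
\item[(ii)] If $f$ has degree at most $d-2$ and $H$ is the indicator that two given ladders agree on a given common block, then $\pE[fH]=\pE[f]$.
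\end{enumerate}
\end{lemma}
\begin{proof}
For (i), consider the vectors with $|\alpha|\le d/2$, and write $\alpha\sim\alpha'$ if $\alpha-\alpha'$ is derivable. By $(*)$ this is an equivalence relation. Pick a representative $\alpha_0$ in each class. For $f=\sum_\alpha f_\alpha\chi_\alpha$, property $(*)$ gives
\[
\pE[|f|^2]=\sum_{\alpha\sim\alpha'}f_\alpha\overline{f_{\alpha'}}\,\omega^{\phi(\alpha-\alpha')}=\sum_{\alpha_0}\Big|\sum_{\alpha\sim\alpha_0}f_\alpha\,\omega^{\phi(\alpha-\alpha_0)}\Big|^2\ge0.
\]

For (ii), let $i\ne i'$ share their $k$-th block. For $\theta\in\F_q$, the matrix with entries $\theta$ at $(i,k)$, $-\theta$ at $(i',k)$ and zero elsewhere is a relation. Its boundary $\alpha_\theta$ is derivable, and by \eqref{eq:relation},
\[
H=\frac1q\sum_{\theta\in\F_q}\omega^{\theta(\xi_{i,k}-\xi_{i',k})}=\frac1q\sum_{\theta\in\F_q}\omega^{-\phi(\alpha_\theta)}\chi_{\alpha_\theta}.
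\]
If $|\alpha|\le d-2$, then by $(*)$ the vector $\alpha+\alpha_\theta$ is derivable exactly when $\alpha$ is, and the values of $\phi$ add up. Hence $\pE[\chi_\alpha H]=\pE[\chi_\alpha]$.
\end{proof}

\subsection{Verifying the constraints}

\begin{proof}[Proof of Theorem \ref{thm:sos}]
Define $y(z)$ by \eqref{eq:y}, with $F=F(z)$ and with $j_T=z_i$ for every tube $T$ of ladder $i$. Each $y_{uv}(z)$ is a $0/1$ function of at most one coordinate of $z$. Substituting $y=y(z)$ and applying $\pE$ therefore defines a functional on polynomials of degree at most $2r+1$.

Let $f$ have degree at most $r$. Then $\pE[f^2]\ge0$ by Lemma \ref{lem:functional}(i). Let $g\ge0$ be a constraint. If $g(y(z))\ge0$ for all $z$, put $H=1$. Otherwise, by Lemma \ref{lem:triangle}, $g=y_{uv}+y_{vw}-y_{uw}$ with $(u,w)$ linked by a tube $T$ of some ladder $i$. In that case, consider each of $(u,v)$, $(v,w)$ that is a unit arc of $T$, and take the indicator that $i$ agrees with the owner on the block of this arc. Let $H$ be the product of these at most two indicators.

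When $H=1$, any such arc on rung $z_i$ belongs to $F(z)$. So Lemma \ref{lem:triangle} gives $gH\ge0$ for all $z$. In both cases, $g$ and $H$ together depend on at most three coordinates. Using part (ii) of Lemma \ref{lem:functional} at most twice and then part (i), we obtain
\[
\pE[f^2g]=\pE[f^2gH]=\pE\big[(f\sqrt{gH})^2\big]\ge0.
\]
The degree conditions hold because $2r+3\le d-2$ and $r+3\le d/2$.

We have a solution to level $r$. Connectors have $y_e=0$, so its value is $Q/q$ by \eqref{eq:cost}. By Lemma \ref{lem:opt}, the gap is at least $q/128$. The graph has $\Theta(L^7KN)=\Theta(rq^{18}\log^5q)$ vertices. By Bertrand's postulate we can choose a prime $q=\Omega((n/r)^{1/18}/\log(n/r))$ for which this number is at most $n$.
\end{proof}

\section{A lower bound for all small linear programs}\label{sec:lp}

We keep the system and the functional of Section \ref{sec:sos}, with $r=q$. Let $m=|I|=q^{O(1)}$.

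\subsection{The lifted instance}

Identify $\Gamma$ with the additive group of the field $\F_L$. Let $M=L^{\ell+1}$ be the least power of $L$ with $M\ge(2mL)^{80}$, and let $\Sigma=\F_L^{\ell+1}$. For $a,b\in\Sigma$, put
\[
a\diamond b=a_0+b_0+\sum_{j=1}^{\ell}a_jb_j\in\Gamma.
\]
For $\mathbf a,\mathbf b\in\Sigma^I$ we apply $\diamond$ in each coordinate. If $\mathbf a$ and $\mathbf b$ are independent and uniform, then $\mathbf a\diamond\mathbf b$ is uniform in $\Gamma^I$.

The \emph{lifted system} has ground set $W\times\Sigma$, ladders $I\times\Sigma$, and $DM$ colors, which we identify with $[D]\times\Sigma$. If $i$ has color $c$, then $(i,a)$ has color $(c,a)$ and rungs $X_{i,\zeta}\times\Sigma$. Let $G$ be its graph and $P$ its set of points. The graph has $n=q^{O(1)}$ vertices. In this section, $Q=|P||W|$ refers to this new set of points.

\paragraph{Cost vectors.} For $\mathbf a\in\Sigma^I$, keep only the ladders $(i,\mathbf a_i)$ and the elements $(w,\mathbf a_{o})$, where $o$ is the owner of $w$. This gives a recolored copy of the original system, which is sound. Its graph $G_{\mathbf a}$, built with the same $DM$ colors, is a subgraph of $G$. Let $c_{\mathbf a}$ be $1$ on the unit arcs of $G_{\mathbf a}$, $Q$ on its connectors, and zero on all other arcs of $G$. By Lemma \ref{lem:opt}, $\OPT(c_{\mathbf a})\ge Q/128$.

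\paragraph{Multicuts.} For $\mathbf b\in\Sigma^I$, let $F_{\mathbf b}$ consist of the following arcs.
\begin{enumerate}
\item Every unit arc $(p,(w,a))$ such that $w=(k,\nu,\gamma)$ has owner $o$ and the first coordinate of $\gamma$ is $\xi_{o,k}(a\diamond\mathbf b_o)$.
\item For every tube $T$ of a ladder $(i,a)$ and every unit arc on rung $a\diamond\mathbf b_i$ of $T$ not taken in step 1, all connectors of $T$ leaving the head of this arc.
\end{enumerate}
By Lemma \ref{lem:convex}, a path from $s_T$ to $t_T$ uses a unit arc on each rung of $T$, followed by a connector of $T$. So $F_{\mathbf b}$ is a multicut of $G$.

\begin{lemma}\label{lem:pattern}
There is a function $f$ of degree at most $2$ on $\Gamma^I$ with $c_{\mathbf a}(F_{\mathbf b})=f(\mathbf a\diamond\mathbf b)$ for all $\mathbf a,\mathbf b$, and $\pE[f]=Q/q$.
\end{lemma}
\begin{proof}
Let $z=\mathbf a\diamond\mathbf b$. The unit arcs of $F_{\mathbf b}$ in $G_{\mathbf a}$ form a copy of $F(z)$ and cost $Q/q$. Step 2 takes connectors of $G_{\mathbf a}$ at the $k$-th element of rung $z_i$ of ladder $i$ exactly when $i$ disagrees with the owner on its $k$-th block. The number of these connectors, over all tubes of the ladder, is some $\kappa(z_i)$ that depends only on the position of the rung. Writing $H_{i,k}$ for the indicator of agreement, we get
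\[
f(z)=Q/q+Q\sum_{i,k}\kappa(z_i)\,(1-H_{i,k}(z)).
\]
By Lemma \ref{lem:functional}(ii), $\pE$ vanishes on each term of the sum.
\end{proof}

\subsection{Rectangles}

A \emph{rectangle} is a set $A\times B$ with $A,B\subseteq\Sigma^I$. A non-empty set $A$ is \emph{dense outside} $J\subseteq I$ if, for every non-empty $J'\subseteq I\setminus J$, each value on $J'$ is taken by at most an $M^{-0.8|J'|}$ fraction of $A$. A rectangle is \emph{$J$-regular} if both its sides are constant on $J$ and dense outside $J$. The next lemma is a form of the decomposition in \cite{KMR}.

\begin{lemma}\label{lem:decomposition}
Every rectangle can be partitioned into rectangles $R$, each $J_R$-regular for some $J_R$, such that $\sum_R|R|\,M^{|J_R|/20}\le M^{2m}$.
\end{lemma}
\begin{proof}
We maintain a partition into rectangles $R$, each with a set $J$ on which both sides are constant. We start with one rectangle and $J=\emptyset$. The potential of $(R,J)$ is $|R|^{1/2}M^{m-0.95|J|}$, so the initial potential is at most $M^{2m}$.

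Suppose that $A\times B$ is not $J$-regular. By symmetry, assume that the set $A'$ of members of $A$ taking some value on some $J'\subseteq I\setminus J$ has relative size $\theta>M^{-0.8j}$, where $j=|J'|\ge1$. We split the rectangle into $(A\setminus A')\times B$, which keeps $J$, and the rectangles $A'\times B'$, which get $J\cup J'$. Here $B'$ ranges over the at most $M^j$ classes of $B$ according to the value on $J'$. Empty rectangles are discarded. By Cauchy--Schwarz, the potential is multiplied by at most
\[
\sqrt{1-\theta}+\sqrt\theta\,M^{j/2}M^{-0.95j}\le1-\theta/2+\theta M^{-0.05j}\le1.
\]
Each split either shrinks a rectangle or enlarges its set $J$, so the process ends. Finally, $|R|\le M^{2(m-|J|)}$ implies that the potential of $(R,J)$ is at least $|R|\,M^{|J|/20}$.
\end{proof}

Define the real function
\[
\Psi(z)=\sum_{|\alpha|\le d}\pE[\chi_\alpha]\,\overline{\chi_\alpha(z)}.
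\]
For uniform $z$ we have $\E[\Psi(z)f(z)]=\pE[f]$ whenever $f$ has degree at most $d$. There are at most $(mL)^j$ vectors $\alpha$ with $|\alpha|\le j$, so $|\Psi|\le(mL)^d$.

\begin{lemma}\label{lem:rectangle}
For every rectangle $A\times B$ and independent uniform $\mathbf a,\mathbf b$,
\[
\E[\Psi(\mathbf a\diamond\mathbf b)\,\one_A(\mathbf a)\one_B(\mathbf b)]\ge-2^{1-d}.
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:decomposition}. The rectangles with $|J_R|>d/4$ have total probability at most $M^{-d/80}$. Their contribution is at least $-(mL)^dM^{-d/80}\ge-2^{-d}$. It remains to show that $\E_R[\Psi(z)]\ge-2^{-d}$ when $R$ is $J$-regular with $|J|\le d/4$. Here $\E_R$ averages over $(\mathbf a,\mathbf b)\in R$, and $z=\mathbf a\diamond\mathbf b$.

For a non-trivial character $\psi$ of $\Gamma$, the matrix $(\psi(a\diamond b))_{a,b\in\Sigma}$ is the Kronecker product of an $L^\ell\times L^\ell$ matrix with orthogonal rows and an $L\times L$ matrix of rank one. All entries have modulus one, so its operator norm is $L^{\ell/2+1}\le M^{0.55}$. On any $j$ coordinates outside $J$, the distributions of $\mathbf a$ and $\mathbf b$ have Euclidean norm at most $M^{-0.4j}$. Therefore
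\begin{equation}\label{eq:decay}
|\E_R[\chi_{\alpha'}(z)]|\le M^{-|\alpha'|/4}\qquad\text{if $\alpha'$ vanishes on $J$.}
\end{equation}

On $R$, the restriction $z_J$ has a constant value $\zeta$. In the sum defining $\Psi$, let $\alpha'$ be the part of $\alpha$ outside $J$. By \eqref{eq:decay}, the terms with $|\alpha'|>d/4$ contribute at most $(mL)^dM^{-d/16}\le2^{-d}$ in absolute value. In the other terms, the part of $\alpha$ on $J$ is unrestricted. Summing over it shows that they contribute
\begin{equation}\label{eq:main}
L^{|J|}\sum_{|\alpha'|\le d/4}\pE\big[\one[z_J=\zeta]\,\chi_{\alpha'}\big]\;\overline{\E_R[\chi_{\alpha'}(z)]}.
\end{equation}
On functions of a fixed set of at most $d/2$ coordinates, $\pE$ is the expectation of a probability distribution. Indeed, each non-negative such function is a square covered by Lemma \ref{lem:functional}(i). Hence $|\pE[\one[z_J=\zeta]\chi_{\alpha'}]|\le\pE[\one[z_J=\zeta]]$, and \eqref{eq:main} is at least
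\[
L^{|J|}\,\pE\big[\one[z_J=\zeta]\big]\Big(1-\sum_{j\ge1}(mLM^{-1/4})^j\Big)\ge0.\qedhere
\]
\end{proof}

\subsection{Putting the pieces together}

\begin{proof}[Proof of Theorem \ref{thm:lp}]
Take a linear relaxation for $G$ with $t$ inequalities and gap at most $q/256$. For every $\mathbf a$, it satisfies $c_{\mathbf a}\cdot x\ge2Q/q$. We apply the factorization argument of Yannakakis \cite{Yannakakis}. By Farkas' lemma, on the polyhedron, $c_{\mathbf a}\cdot x-2Q/q$ is a non-negative combination of the constant $1$ and the $t$ slacks. Evaluating at a point that projects to $F_{\mathbf b}$ gives non-negative functions $u_j,v_j$ with
\[
f(\mathbf a\diamond\mathbf b)-2Q/q=\sum_{j=0}^{t}u_j(\mathbf a)\,v_j(\mathbf b),
\]
where $f$ is the function of Lemma \ref{lem:pattern}. The left side is at most $Qn^2$, so $(\max u_j)(\max v_j)\le Qn^2$. Writing $u_j$ and $v_j$ as integrals of the indicators of their level sets, we see that $u_jv_j$ is a non-negative combination of indicators of rectangles, of total weight at most $Qn^2$.

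Multiply the identity by $\Psi(\mathbf a\diamond\mathbf b)$ and average. Lemmas \ref{lem:pattern} and \ref{lem:rectangle} give
\[
-Q/q\ge-(t+1)\,Qn^2\,2^{1-d}.
\]
Thus $t+1\ge2^{d-1}/(qn^2)$. Since $d>2q$ and $n=q^{O(1)}$, this forces $t>2^q$ for large $q$. For a prescribed number of vertices $n$, we take a prime $q=n^{\Omega(1)}$ and add isolated vertices.
\end{proof}

\section{A stronger bound for Sherali-Adams}\label{sec:sa}

\subsection{The instance}

We use Section \ref{sec:random} with $\Gamma=\mathbb Z_L$ for a large $L$, with $N=1$, and with every $g_k$ the identity. There is one ladder of each color, and its rungs partition $W$.

Two elements of one block never share a rung. For two elements of different blocks, the number of ladders in which they share a rung is binomial with mean $128$. It is at least $K$ with probability at most $(128e/K)^K\le2^{-K}\le L^{-8}$. There are at most $(KL)^2$ pairs. By Lemma \ref{lem:sound}, we can therefore fix a sound system in which any two elements share a rung in at most $K$ ladders.

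The \emph{location} of $(p,w)^\pm$ is $p$, and every other vertex is its own location. A tube whose line passes through $p$ contains all vertices located at $p$. By Lemma \ref{lem:lines}, two vertices at different locations lie in at most one common tube.

\subsection{The local distributions}

Let $\rho=2r+3$ and $\Delta=K\rho^2$. We may assume $\rho\le L$, since otherwise the bound we prove is less than $1$. Fix a set $U$ of at most $\rho$ vertices. Let $E_p(U)$ be the set of unit arcs at $p$ with both ends in $U$.

A tube is \emph{seen} by $U$ if it contains two vertices of $U$ at different locations, or if two arcs of some $E_p(U)$ are on the same rung of it. At most $\binom\rho2+K\binom{\lfloor\rho/2\rfloor}2\le\Delta$ tubes are seen. Let $k_p(U)$ be the number of seen tubes through $p$. A \emph{blind draw} at $p$ returns at most one arc of $E_p(U)$, each with probability $1/L$. We sample as follows, with all choices independent.
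\begin{enumerate}
\item Every seen tube $T$ picks a uniform rung $j_T$. All unit arcs inside $U$ on this rung are put in $F$.
\item At every point $p$ with $E_p(U)\neq\emptyset$, we make $\Delta-k_p(U)$ blind draws and put the returned arcs in $F$.
\item We define $y$ on $U\times U$ by \eqref{eq:y}.
\end{enumerate}
The two vertices of a linked pair have different locations. If they are in $U$, their tube is seen, so step 3 is well defined. Let $\mu_U$ be the resulting distribution. By Lemma \ref{lem:triangle} and step 1, it satisfies all constraints inside $U$.

\begin{lemma}\label{lem:consistent}
If $U\subseteq U'$ and $|U'|\le\rho$, then $\mu_U$ is the marginal of $\mu_{U'}$.
\end{lemma}
\begin{proof}
Every tube seen by $U$ is seen by $U'$. Let $T$ be seen by $U'$ but not by $U$. It meets $U$ in at most one location, so $j_T$ can affect $y$ on $U\times U$ only through one set $E_p(U)$, where $T$ passes through $p$. The arcs of this set lie on distinct rungs of $T$. The effect of $j_T$ is thus exactly that of a blind draw for $U$ at $p$.

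A blind draw for $U'$, restricted to $E_p(U)$, is also a blind draw for $U$. So each point with $E_p(U)\ne\emptyset$ receives
\[
\big(k_p(U')-k_p(U)\big)+\big(\Delta-k_p(U')\big)=\Delta-k_p(U)
\]
blind draws. They are independent of each other, of the draws at other points, and of the tubes seen by $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sa}]
By Lemma \ref{lem:consistent}, the distributions give a solution to level $r$. Connectors have $y_e=0$. If $U$ consists of the two ends of a unit arc $e$, no tube is seen, so $\Pr[y_e=1]\le\Delta/L$. The value is therefore at most $Q\Delta/L$. By Lemma \ref{lem:opt}, the gap is at least $L/(128K\rho^2)$. The graph has $\Theta(L^7\log L)$ vertices, so we can take $L=\Theta((n/\log n)^{1/7})$.
\end{proof}

\section{Directed Sparsest Cut}\label{sec:sparsest}

To relax Directed Sparsest Cut, we drop the constraints $y_{st}=1$ and minimize the ratio of $\pE[\sum_ec_ey_e]$ to $\pE[\sum_{(s,t)\in\mathcal D}y_{st}]$. Our solutions still satisfy the dropped constraints, so they remain feasible if the relaxation also imposes a lower bound on the number of separated pairs. We use the usual greedy reduction between the two problems.

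\begin{proof}[Proof of Corollary \ref{cor:sparsest}]
Take a multicut instance with a hierarchy solution of value $\OPT/\gamma$, and let $h=\sum_{j\le|\mathcal D|}1/j=O(\log n)$. We claim that for some non-empty $\mathcal D'\sub\mathcal D$, every set of arcs that separates $j\ge1$ pairs of $\mathcal D'$ costs at least $j\cdot\OPT/(h|\mathcal D'|)$. If not, start from $\mathcal D'=\mathcal D$, repeatedly delete a violating set of arcs, and remove the separated pairs from $\mathcal D'$. The fractions $j/|\mathcal D'|$ sum to at most $h$, so we obtain a multicut of cost less than $\OPT$, a contradiction.

With the pairs $\mathcal D'$, the optimal sparsity is at least $\OPT/(h|\mathcal D'|)$. The hierarchy solution has $\pE[y_{st}]=1$ for all of these pairs, so its ratio is $\OPT/(\gamma|\mathcal D'|)$. The gap is at least $\gamma/h$.
\end{proof}

\section{Future directions}

\begin{enumerate}
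\item Our results show that the gaps are polynomial, but do not determine their exponents. Can a constant number of Sum-of-Squares levels improve the exponent of the flow-cut gap at all?
\item Does Theorem \ref{thm:lp} hold for arbitrary semidefinite relaxations? The lifting theorem of Lee, Raghavendra, and Steurer \cite{LRS} is a natural starting point, but we do not see how to apply it while keeping the graph polynomial in the gap.
\item Our sparsest cut bounds allow an arbitrary set of arcs to be deleted. Do they also hold when the solution must consist of the arcs leaving a single set of vertices?
\end{enumerate}

\end{document}
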